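\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Hscr}{\mathscr H}
\newcommand{\pfrak}{\mathfrak p}
\newcommand{\ofrak}{\mathfrak o}
\newcommand{\ffrak}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sys}{sys}
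\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\begin{document}

\title[Local maxima of the determinant of the Laplacian]
{Local maxima of the determinant of the Laplacian at congruence Hurwitz surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every large prime $p\equiv\pm1 \pmod 7$, the three Hurwitz surfaces with automorphism group $\PSL_2(\Fp)$ are strict local maxima of the determinant of the Laplacian. This gives an explicit infinite family of local minima of the Osgood-Phillips-Sarnak height on the moduli spaces of closed Riemann surfaces. The Hessian of the height at these points is asymptotic to $1/(3\pi(g-1))$ times the Weil-Petersson metric. Almost all of the same surfaces are shown to be strict local maxima of the systole. The proof combines Duke's theorem and the flattening lemma of Bourgain and Gamburd with a counting estimate for factorizations of elements of a congruence subgroup.
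\end{abstract}

\maketitle

\section{Statement of results}

Let $M$ be a closed oriented hyperbolic surface of genus $g\geq 2$, and let $\Det^\ast\Delta$ be the zeta-regularized product of the nonzero eigenvalues of its Laplacian. The \emph{height} of $M$ is
$$
\Hscr(M):=-\log\Det^\ast\Delta\ .
$$
Osgood, Phillips and Sarnak \cite{OPS} proved that among the metrics of given area in a conformal class, the one of constant curvature is the unique minimizer of the height. The search for extremal metrics is thereby reduced to the study of $\Hscr$ as a smooth function on the moduli space $\mathcal M_g$. This function is proper by a theorem of Wolpert \cite{Wolpert87}, so it has minima in every genus. The problem of finding them goes back to \cite{OPS} (see also \cite{Sarnak90}).

In genus one the minimum is the hexagonal torus \cite{OPS}. Among flat tori of higher dimension, Sarnak and Str\"ombergsson \cite{SS} showed that $D_4$, $E_8$ and the Leech lattice give local minima. For $g\geq2$ the natural candidates are the surfaces with many automorphisms. Every quasiplatonic surface is a critical point of $\Hscr$ (see \cite[Prop.\ 7.1]{Kalvin}), but symmetry does not determine the sign of the Hessian. For the Bolza surface, numerical work points to a local minimum \cite{Strohmaier}, and the type of this critical point for certain thermal functionals has been certified by computer \cite{deOliveira}. The complex Hessian of the Selberg zeta function is studied in \cite{FRZ}. To our knowledge, no specific surface of genus $g\geq3$ has been shown to be a local minimum of the height. In this paper we determine the Hessian asymptotically for the classical family of Hurwitz surfaces.

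Let $F=\Q(\cos(2\pi/7))$, with ring of integers $\ofrak$ and real places $\sigma_1,\sigma_2,\sigma_3$. Let $B$ be the quaternion algebra over $F$ ramified exactly at $\sigma_2$ and $\sigma_3$, and let $\Ocal\subset B$ be a maximal order. Through $\sigma_1$ the norm one group $\Ocal^1$ embeds in $\SL_2(\R)$, and $\Ocal^1/\pm1$ is the $(2,3,7)$ triangle group (see \cite{KSV}). A prime $p\equiv\pm1\pmod 7$ splits into three primes of $F$. For each such prime $\pfrak$, set
$$
\Gamma(\pfrak)=\{\gamma\in\Ocal^1\mid \gamma\equiv1 \bmod \pfrak\Ocal\}\ ,\qquad M(\pfrak)=\Gamma(\pfrak)\backslash\mathbb H\ .
$$
The surface $M(\pfrak)$ has genus $g=1+p(p^2-1)/168$, and its automorphism group $\PSL_2(\Fp)$ has the largest possible order $84(g-1)$. The three primes above $p$ give three nonisomorphic surfaces, and these are all the Hurwitz surfaces with this group \cite{Macbeath}. We represent tangent vectors to Teichm\"uller space by harmonic Beltrami differentials $\mu$, with the Weil-Petersson norm $\Vert\mu\Vert^2=\int_M|\mu|^2dA$.

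\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the Hessian of the height at the critical point $M(\pfrak)$ satisfies
$$
\Hess\Hscr(\mu,\mu)=\bigl(1+O(p^{-c})\bigr)\,\frac{\Vert\mu\Vert^2}{3\pi(g-1)}\ ,
$$
uniformly in $\mu$. In particular, for all sufficiently large $p\equiv\pm1\pmod 7$ and all $\pfrak\mid p$, the surface $M(\pfrak)$ is a nondegenerate local minimum of $\Hscr$.
\end{theorem}

\begin{corollary}\label{cor:metrics}
For these primes, $M(\pfrak)$ is a strict local maximum of $\Det^\ast\Delta$ among all smooth metrics of area $4\pi(g-1)$, up to isometry. For infinitely many $g$, the height has at least three distinct local minima on $\mathcal M_g$.
\end{corollary}

\noindent
These statements are local. We make no claim that $M(\pfrak)$ is a global minimum, and we have not computed how large $p$ must be.

The method also applies to the systole, the length of a shortest closed geodesic.

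\begin{theorem}\label{thm:systole}
For all $\pfrak$ outside a set of density zero, $M(\pfrak)$ is a strict local maximum of the systole on $\mathcal M_g$. Moreover, if $\mathcal S$ is its set of shortest closed geodesics, then
\begin{equation}\label{eqn:design}
\frac1{\#\mathcal S}\sum_{\gamma\in\mathcal S}d\ell_\gamma(\mu)^2=\bigl(1+O(p^{-c})\bigr)\sys(M(\pfrak))\,\frac{\Vert\mu\Vert^2}{3\pi(g-1)}\ .
\end{equation}
\end{theorem}

\noindent
Schmutz proved that the principal congruence covers of the modular curve maximize the systole \cite{Schmutz94}, and that the Klein quartic is a local but not a global maximum \cite{Schmutz93}. The closed local maxima constructed in \cite{Schmutz93} have bounded systole, and those of Fortier Bourque and Rafi \cite{FBR} have systole $O(\log\log g)$. The surfaces in Theorem \ref{thm:systole} have systole $\frac43\log g+O(1)$ (cf.\ \cite{BS,KSV}).

Here is an outline of the proof of Theorem \ref{thm:main}. The height is essentially a renormalized sum of $e^{-\ell}$ over closed geodesics, and the second derivative of one term is $e^{-\ell}(\dot\ell^2-\ddot\ell)$. For a random geodesic, $\dot\ell^2$ and $\ddot\ell$ have the same mean. This is the agreement between the descriptions of the Weil-Petersson metric by McMullen \cite{McMullen} and by Thurston and Wolpert \cite{Wolpert86,Wolf}. The main terms therefore cancel, except for a positive contribution from the cutoff in the renormalization.

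To see this contribution, we must show that the closed geodesics of $M(\pfrak)$, down to the shortest ones, behave like random ones up to an error $p^{-c}$. Duke's theorem controls the correlation of $\mu$ at nearby points of a geodesic. But $\dot\ell^2$ also involves points as far apart as $\ell/2$. For those we use the flattening lemma of \cite{BG} in the group of automorphisms. Its hypothesis is verified by a counting estimate, Theorem \ref{thm:count}, which is proved in the last section and can be read on its own.

\section{The second variation formula}

\subsection{Preliminaries}\label{sec:prelim}
Throughout, $p$ is large, $M=M(\pfrak)$, $\Gamma=\Gamma(\pfrak)$, and $G=\Ocal^1/\Gamma=\SL_2(\Fp)$. Implied constants are independent of $\pfrak$ and $\mu$, but may depend on $\eps>0$ and on exponents that have been fixed. The constant $c>0$ may change from line to line. We write $N$ and $\tr$ for the reduced norm and trace of $B$, and $\Nm$ for the absolute value of the norm from $F$ to $\Q$. We regard $F$ as a subfield of $\R$ through $\sigma_1$.

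The field $F$ has narrow class number one. By the unit theorem, $\pfrak$ has a generator $\varpi$ with
\begin{equation}\label{eqn:generator}
|\varpi|\asymp p\ ,\qquad 1\ll|\sigma_i\varpi|\leq1\quad (i=2,3)\ .
\end{equation}
By the Jacquet-Langlands correspondence and \cite{BB}, the infinite dimensional automorphic representations of $B^\times$ satisfy the bound $\theta=7/64$ towards the Ramanujan conjecture at all split places. In particular,
\begin{equation}\label{eqn:gap}
\lambda_1(M)\geq \tfrac14-\theta^2\ .
\end{equation}

The $(2,3,7)$ orbifold is rigid, so $M$ has no nonzero $G$-invariant holomorphic quadratic differential. Hence every smooth $G$-invariant function on Teichm\"uller space is critical at $M$. Its Hessian there may be computed along any path with the given tangent vector. From now on we normalize $\mu$ by
\begin{equation}\label{eqn:normalize}
\Vert\mu\Vert^2=4\pi(g-1)\ ,
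\end{equation}
so that $|\mu|^2$ has mean one. The mean value inequality gives $\Vert\mu\Vert^2_\infty\ll g$.

If $\gamma\in\Gamma\setminus\{1\}$ has trace $t$, then $2-t=N(\gamma-1)\in\pfrak^2$. So $t$ belongs to
$$
\Tcal=\{t\in\ofrak\mid t\equiv2\bmod\pfrak^2,\ |t|>2,\ |\sigma_2t|<2,\ |\sigma_3t|<2\}\ ,
$$
and $\gamma$ has length $\ell_t$, where $2\cosh(\ell_t/2)=|t|$. Taking norms shows that distinct elements of $\Tcal\cup\{2\}$ differ by at least $p^2/16$. Thus, with $\Tcal(T)=\{t\in\Tcal\mid T\leq|t|<2T\}$,
\begin{equation}\label{eqn:traces}
\#\Tcal(T)\ll Tp^{-2}\ ,\qquad \Tcal(T)=\emptyset\ \text{ unless }\ T\gg p^2\ .
\end{equation}

\subsection{Sums over closed geodesics}
Sums over $\gamma$ run over all oriented closed geodesics, primitive or not. We write $\ell=\ell_\gamma$ for the length, and $\ell_0$ for the length of the underlying primitive geodesic. The ratio $\ell_0/\ell$ is constant on Teichm\"uller space.

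Let $\Omega=\Ocal^1\backslash\SL_2(\R)$ be the unit tangent bundle of the $(2,3,7)$ orbifold. The geodesic flow is right multiplication by $a_r=\operatorname{diag}(e^{r/2},e^{-r/2})$. The map $T^1M\to\Omega$ is a covering of degree $m=84(g-1)\asymp p^3$. For a function $\psi$ on $T^1M$, let $\langle\psi\rangle$ be the function on $\Omega$ obtained by averaging over the fibers. For $t\in\Tcal$, set
$$
\Sigma_t=\{\Ocal^1x\in\Omega\mid \gamma x=\pm xa_{\ell_t}\text{ for some }\gamma\in\Gamma\text{ with }\tr\gamma=t\}\ .
$$
This is a finite union of closed orbits. We give it arc length measure, and denote its total length by $|\Sigma_t|$. The orbits in $T^1M$ lying over $\Sigma_t$ correspond bijectively to the closed geodesics of trace $t$. Hence
\begin{equation}\label{eqn:mass}
\sum_{\tr\gamma=t}\ell_0=m|\Sigma_t|\ .
\end{equation}

Let $q$ be the holomorphic quadratic differential obtained by multiplying $\bar\mu$ by the metric. Define $\varphi:T^1M\to\mathbb C$ by evaluating $q$ on unit vectors, so that $|\varphi|=|\mu|$. Put $f_1=\real\varphi$, $f_2=\imag\varphi$, and $u=2(\Delta+2)^{-1}|\mu|^2$, where $\Delta\geq0$. Define
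\begin{align*}
C_i(t,r)&=\int_{\Sigma_t}\bigl\langle f_i(\,\cdot\,)f_i(\,\cdot\,a_r)\bigr\rangle\ ,\\
P_t&=2\int_0^{\ell_t/2}C_1(t,r)\,dr\ ,\\
Q_t&=\int_{\Sigma_t}\langle u\rangle+\int_0^{\ell_t/2}\frac{\cosh(\ell_t/2-r)}{\sinh(\ell_t/2)}\,C_2(t,r)\,dr\ .
\end{align*}

\begin{lemma}\label{lem:variation}
Let dots denote derivatives at $M$ along the Weil-Petersson geodesic tangent to $\mu$. Then
$$
\sum_{\tr\gamma=t}\frac{\ell_0}{\ell}\,\dot\ell^{\,2}=mP_t\ ,\qquad \sum_{\tr\gamma=t}\frac{\ell_0}{\ell}\,\ddot\ell=mQ_t\ .
$$
\end{lemma}

\begin{proof}
Let $x$ be a unit tangent vector to $\gamma$. The first variation of length and Wolf's formula \cite[Thm.\ 1.1]{Wolf}, neither of which requires $\gamma$ to be simple, read
\begin{align*}
\dot\ell&=\int_0^\ell f_1(xa_s)\,ds\ ,\\
\ddot\ell&=\int_0^\ell u(xa_s)\,ds+\int_0^\ell\!\int_{-\ell/2}^{\ell/2}\frac{\cosh(\ell/2-|r|)}{2\sinh(\ell/2)}f_2(xa_s)f_2(xa_{s+r})\,dr\,ds\ .
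\end{align*}
By periodicity, $\dot\ell^{\,2}=\int_0^\ell\int_{-\ell/2}^{\ell/2}f_1(xa_s)f_1(xa_{s+r})\,dr\,ds$. The factor $\ell_0/\ell$ turns each integral in $s$ into an integral over the primitive orbit. Now sum over $\gamma$, and note that $C_i(t,r)$ is even in $r$ because $\Sigma_t$ is invariant under the flow.
\end{proof}

\subsection{Truncating the height}
Fix a smooth function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $L\geq3$, set
$$
W_L(\ell)=\frac{\chi(\ell-L)}{e^\ell-1}\ ,\qquad \Hscr_L=\sum_\gamma\frac{\ell_0}{\ell}\,W_L(\ell)\ .
$$
The sum is locally finite on Teichm\"uller space, and it is invariant under the mapping class group. We compare $\Hscr_L$ with $\Hscr$ using a smoothed prime geodesic theorem.

\begin{lemma}\label{lem:pgt}
There is $\eta>0$ with the following property. If $M'$ is a hyperbolic surface that is $2$-bi-Lipschitz to $M$, and $\psi$ is smooth and supported in $[-1,1]$, then for $L\geq2$ the closed geodesics of $M'$ satisfy
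$$
\sum_\gamma\frac{\ell_0\,\psi(\ell-L)}{e^\ell-1}=\int\psi+O\bigl(ge^{-\eta L}\Vert\psi\Vert_{C^4}\bigr)\ .
$$
\end{lemma}

\begin{proof}
Let $h(r)=\int_\R e^{-|\ell|/2}\psi(|\ell|-L)e^{ir\ell}d\ell$, and write the eigenvalues of $M'$ as $\frac14+r_j^2$. By the Selberg trace formula, the sum equals
$$
\sum_{j\geq0} h(r_j)-(g-1)\int_\R h(r)\,r\tanh(\pi r)\,dr\ .
$$
The zero eigenvalue contributes $\int\psi+O(e^{-L}\Vert\psi\Vert_\infty)$. By \eqref{eqn:gap} and the min-max principle, the other $r_j$ lie in a fixed strip $|\imag r|\leq\frac12-\eta$. There $h(r)\ll e^{-\eta L}(1+|r|)^{-4}\Vert\psi\Vert_{C^4}$. Finally, Neumann bracketing on the triangles of $M$ shows that $O(gR^2)$ of the $r_j$ satisfy $|r_j|\leq R$, for $R\geq1$.
\end{proof}

\begin{proposition}\label{prop:tail}
At $M$ we have $\Hess(\Hscr-\Hscr_L)(\mu,\mu)\ll g^2e^{-\eta L/4}$.
\end{proposition}

\begin{proof}
Let $\mu_1=\mu/\Vert\mu\Vert_\infty$, and let $M_\tau$ be the surface with Beltrami coefficient $\tau\mu_1$. If $e^{2\phi}|dz|^2$ is the metric of $M$, then $e^{2\phi}|dz+\tau\mu_1d\bar z|^2$ has curvature $-1+O(\tau)$, because the derivatives of the harmonic differential $\mu_1$ are bounded. By the maximum principle, this metric is within a factor $1+O(\tau)$ of the hyperbolic metric of $M_\tau$. So Lemma \ref{lem:pgt} applies to $M_\tau$ for $|\tau|\leq\tau_0$, where $\tau_0\leq1/2$ is an absolute constant.

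Up to a constant depending on $g$, the height equals $-\log Z'(1)$, where $Z$ is the Selberg zeta function \cite{Sarnak87}. For $s>1$,
$$
-\log Z(s)=\sum_\gamma\frac{\ell_0}{\ell}\,\frac{e^{(1-s)\ell}}{e^\ell-1}\ .
$$
For $j\geq1$ let $\chi_j(\ell)=\chi(\ell-L-j)-\chi(\ell-L-j+1)$, so that $\chi(\ell-L)+\sum_j\chi_j(\ell)=1$. Using lengths on $M_\tau$, put
$$
E_j(s,\tau)=\sum_\gamma\frac{\ell_0}{\ell}\,\frac{e^{(1-s)\ell}\chi_j(\ell)}{e^\ell-1}-\int e^{(1-s)\ell}\chi_j(\ell)\frac{d\ell}{\ell}\ .
$$
Lemma \ref{lem:pgt} gives $E_j\ll ge^{-\eta(L+j)}$, uniformly for $1\leq s\leq2$ and $|\tau|\leq\tau_0$. The integrals do not depend on $\tau$. Subtracting the values of $-\log Z(s)$ at $\tau$ and at $0$, and letting $s\downarrow1$, we obtain
\begin{equation}\label{eqn:series}
(\Hscr-\Hscr_L)(M_\tau)=\text{const}+\sum_{j\geq1}E_j(1,\tau)\ .
\end{equation}

By Bers' simultaneous uniformization, $\ell_\gamma(M_\tau)$ extends to a holomorphic function on the disk $|\tau|<1$. The extension is the complex length in a quasi-Fuchsian group, so it has positive real part. Carath\'eodory's inequality then shows that its first three derivatives are $O(\ell_\gamma(M_\tau))$ for real $|\tau|\leq\tau_0$. Together with Lemma \ref{lem:pgt} for nonnegative $\psi$, this gives $\partial_\tau^3E_j(1,\tau)\ll g(L+j)^3$. Taylor's formula with step $\frac12\tau_0e^{-\eta(L+j)/3}$ now yields
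$$
\partial_\tau^2E_j(1,\tau)\ll g(L+j)^3e^{-\eta(L+j)/3}\qquad(|\tau|\leq\tau_0/2)\ .
$$
Hence \eqref{eqn:series} may be differentiated twice term by term. Summing over $j$ and multiplying by $\Vert\mu\Vert_\infty^2\ll g$ gives the result.
\end{proof}

\section{Asymptotics of the Hessian}

\subsection{Equidistribution on the base}
For $t\in\Tcal$ let $D_t=\Nm(t^2-4)/p^2$, so that $D_t\ll t^2/p^2$. We give $\Omega$ its invariant probability measure.

\begin{proposition}\label{prop:duke}
There are $0<\vartheta<1/2$ and $k\geq1$ such that for all $t\in\Tcal$ and $\Psi\in C^\infty(\Omega)$,
$$
D_t^{1/2-\eps}\ll|\Sigma_t|\ll D_t^{1/2+\eps}\ ,\qquad
\int_{\Sigma_t}\Psi=|\Sigma_t|\int_\Omega\Psi+O\bigl(D_t^{1/2-\vartheta}\Vert\Psi\Vert_{C^k}\bigr)\ .
$$
\end{proposition}

\noindent
This is Duke's theorem \cite{Duke} over $F$ (see \cite{CU} and \cite[\S4]{ELMV}). We recall the standard derivation, since we need the dependence on $\Psi$.

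\begin{proof}
Let $K=F(\gamma)$, where $\gamma^2-t\gamma+1=0$. This field is split at $\sigma_1$ and complex at $\sigma_2,\sigma_3$. The ring $R_t=\ofrak[(\gamma-1)/\varpi]$ is an order of $K$ whose relative discriminant has norm $D_t$. Elements of $\Gamma$ of trace $t$ correspond to embeddings $R_t\to\Ocal$. Hence $\Sigma_t$ is the disjoint union, over the $O(D_t^\eps)$ orders $R\supset R_t$, of the packets $\Sigma(R)$ attached to the optimal embeddings of $R$.

Fix $R$. Let $\ffrak$ be its conductor, $d_K$ the norm of the discriminant of $K/F$, and $D=d_K\Nm(\ffrak)^2\leq D_t$. As $F$ has narrow class number one,
$$
\Omega=B^\times\backslash B_{\mathbb A}^\times/\mathbb A^\times\widehat\Ocal^\times B_{\sigma_2}^\times B_{\sigma_3}^\times\ ,
$$
and the constants are the only one dimensional automorphic representation occurring in $L^2(\Omega)$. As $B$ is split at all finite places, $\Sigma(R)$ with its normalized measure is the image of a single orbit of the adelic torus defined by $K^\times/F^\times$. The class number formula and the Brauer-Siegel theorem give $|\Sigma(R)|=D^{1/2+o(1)}$.

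Suppose $\Psi$ lies in an infinite dimensional automorphic representation $\Pi$. Then $\Pi$ is unramified at all finite places, and its analytic conductor $C(\Pi)$ is comparable to one plus the size of its Casimir eigenvalue. Let $\omega$ be the quadratic character of $K/F$. Waldspurger's formula (\cite{Waldspurger}, \cite[Thm.\ 1.4]{YZZ}) and Siegel's lower bound for $L(1,\omega)$ give
$$
\Bigl|\frac1{|\Sigma(R)|}\int_{\Sigma(R)}\Psi\Bigr|^2\ll D^\eps\,\frac{|L(\frac12,\Pi)L(\frac12,\Pi\otimes\omega)|}{d_K^{1/2}L(1,\Pi,\mathrm{Ad})}\ I_\infty\prod_{v\mid\ffrak}I_v\ .
$$
Here $I_\infty$ is the integral of $|(a\Psi,\Psi)|$ over the diagonal subgroup of $\PGL_2(\R)$. By the uniform decay of matrix coefficients it is $O(\Vert\Psi\Vert^2_{H^2})$. The factor $I_v$ is the integral of the absolute value of the spherical function of $\Pi_v$ over the embedded torus $K_v^\times/F_v^\times$, the units having volume one.

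Let $n=v(\ffrak)$. At distance $d$ in the Bruhat-Tits tree, the spherical function is $O((1+d)q_v^{-d(1/2-\theta)})$. For $0\leq j\leq n$, the units that move the base vertex by $2(n-j)$ have measure $O(q_v^{-j})$. Each other coset of the units moves it by $2n+i$ with $i\geq1$, and each $i$ arises at most twice. Hence $I_v\ll(n+1)^2q_v^{-n(1-2\theta)}$.

By \cite[Thm.\ 1.1]{MV}, $L(\frac12,\Pi\otimes\omega)\ll(C(\Pi)d_K^2)^{1/4-c}$. Also $L(\frac12,\Pi)\ll C(\Pi)$ by convexity, and $L(1,\Pi,\mathrm{Ad})\gg C(\Pi)^{-\eps}$ by the Hoffstein-Lockhart bound (see \cite{BH} for number fields). So the mean of $\Psi$ on $\Sigma(R)$ is $O(D^{-c}C(\Pi)^{O(1)}\Vert\Psi\Vert_{H^2})$. For general $\Psi$ we sum over $\Pi$. By Weyl's law, the powers of $C(\Pi)$ are absorbed by a fixed number of further derivatives. It remains to multiply by $|\Sigma(R)|$ and sum over $R$.
\end{proof}

Combining Proposition \ref{prop:duke} with \eqref{eqn:traces}, we have for any fixed $A$
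\begin{equation}\label{eqn:total}
\sum_{t\in\Tcal(T)}|\Sigma_t|\ll T^2p^{-3+\eps}\qquad(T\leq p^A)\ .
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
The argument rests on the following estimate, whose proof is given in Section \ref{sec:key}.

\begin{proposition}\label{prop:key}
For every $A$ there is $c>0$ such that for all $T\leq p^A$,
$$
\sum_{t\in\Tcal(T)}\Bigl(\bigl|P_t-\tfrac43|\Sigma_t|\bigr|+\bigl|Q_t-\tfrac43|\Sigma_t|\bigr|\Bigr)\ll T^2p^{-3-c}\ .
$$
\end{proposition}

Take $L=A\log p$, where the absolute constant $A$ is so large that $g^2e^{-\eta L/4}\leq p^{-1}$, and write $W=W_L$. By Proposition \ref{prop:tail} and Lemma \ref{lem:variation},
$$
\Hess\Hscr(\mu,\mu)=m\sum_{t\in\Tcal}\bigl(W''(\ell_t)P_t+W'(\ell_t)Q_t\bigr)+O(p^{-1})\ .
$$
Both $W'(\ell_t)$ and $W''(\ell_t)$ are $O(t^{-2})$, and they vanish for $|t|>p^A$. Apply Proposition \ref{prop:key} in $O(\log p)$ dyadic ranges. Since $m\asymp p^3$, this and \eqref{eqn:mass} give
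$$
\Hess\Hscr(\mu,\mu)=\frac43\sum_\gamma\ell_0\,(W''+W')(\ell)+O(p^{-c})\ .
$$
Now
$$
(W''+W')(\ell)=\frac{(\chi''-\chi')(\ell-L)}{e^\ell-1}+O(e^{-2\ell})\ ,
$$
and the error term vanishes for $\ell>L+1$. By \eqref{eqn:traces} and \eqref{eqn:total}, it contributes $O(p^{-4+\eps})$ to the sum. By Lemma \ref{lem:pgt}, the first term contributes
$$
\int(\chi''-\chi')+O(p^{-1})=1+O(p^{-1})\ .
$$
Thus $\Hess\Hscr(\mu,\mu)=\frac43+O(p^{-c})$. In view of \eqref{eqn:normalize}, this is the assertion of the theorem. \qed

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:key}
Give $L^2(G)$ the inner product of the uniform probability measure, and let $L^2_0(G)$ be the subspace of functions of mean zero. Let $\rho$ be the right regular representation, and set $\rho(w)=\sum_{h\in G}w(h)\rho(h)$ for $w:G\to\R$.

We use the flattening lemma \cite[Prop.\ 2]{BG}, in which norms refer to counting measure. It states that for $0<\beta<3/4$ there is $\beta'>0$ such that the following holds for large $p$. If $\nu$ is a symmetric probability measure on $G$ with $\Vert\nu\Vert_\infty<p^{-\beta}$, with $\Vert\nu\Vert_2>p^{-3/2+\beta}$, and with $\nu\ast\nu(H)<p^{-\beta}$ for all proper subgroups $H$, then $\Vert\nu\ast\nu\Vert_2<p^{-\beta'}\Vert\nu\Vert_2$. As in \cite{BG}, we combine it with the multiplicity argument of Sarnak and Xue \cite{SX}.

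\begin{lemma}\label{lem:flat}
For every $\beta>0$ there is $c>0$ with the following property. If $\sum_G|w|\leq1$, and $\sum_{hH}|w|\leq p^{-2\beta}$ for every coset of a proper subgroup, then $\rho(w)$ has norm $O(p^{-c})$ on $L^2_0(G)$.
\end{lemma}

\begin{proof}
We may assume $\beta\leq1/4$. Add a constant to $|w|$ to obtain a probability measure $\nu_0$, and let $\nu=\check\nu_0\ast\nu_0$, where $\check\nu_0(h)=\nu_0(h^{-1})$. Proper subgroups have index at least $p$. So $\nu_0$, and hence every convolution power of $\nu$, gives mass at most $2p^{-2\beta}$ to each coset $hH$, and in particular to each point. Iterating the flattening lemma, we find $n$ bounded in terms of $\beta$ with $\Vert\nu^{\ast n}\Vert_2\leq p^{-3/2+\beta}$.

The operator $\rho(w)^\ast\rho(w)=\rho(\check w\ast w)$ commutes with left translations. Its eigenvalues on $L^2_0(G)$ therefore have multiplicity at least $(p-1)/2$, the least dimension of a nontrivial representation of $G$. Since $|\check w\ast w|\leq\nu$, taking traces gives
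$$
\tfrac12(p-1)\Vert\rho(w)\Vert_{L^2_0}^{4n}\leq|G|\,\Vert(\check w\ast w)^{\ast n}\Vert_2^2\leq|G|\,\Vert\nu^{\ast n}\Vert_2^2\leq p^{1/2}\ . \qedhere
$$
\end{proof}

We now prove Proposition \ref{prop:key} in four steps. By \eqref{eqn:traces}, we may assume $T\gg p^2$.

\medskip
\noindent{\bf Step 1}.
Fix a bounded fundamental domain $\Dcal$ for $\Ocal^1$ in $\SL_2(\R)$, and let $f$ be $f_1$ or $f_2$. For $x\in\SL_2(\R)$ define $v(x)\in L^2(G)$ by $v(x)(h)=f(hx)$. Then $v(\delta x)=\rho(\delta)v(x)$ for $\delta\in\Ocal^1$, and the integrand of $C_i(t,r)$ is
$$
\Psi_r(x)=\bigl(v(x),v(xa_r)\bigr)\ .
$$

In the disk model write $h^\ast q=\mathbf q(z)(h)\,dz^2$. Then $\mathbf q$ is a holomorphic function on the disk. It takes values in $L^2_0(G)$, since $\sum_hh^\ast q=0$. If $x$ is the unit vector $\zeta$ based at $z$, then $\varphi(hx)=\mathbf q(z)(h)\zeta^2$.

The function $\langle|\mu|^2\rangle$ has mean one on the fixed $(2,3,7)$ orbifold. So $\mathbf q$ is bounded in $L^2$ on each compact subset of the disk, uniformly in $\pfrak$ and $\mu$. By Cauchy's estimates, its $j$-th Taylor coefficient has norm $O_R(R^{-j})$ for every $R<1$. Taking real and imaginary parts, we get an expansion on a neighborhood of $\overline\Dcal$,
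\begin{equation}\label{eqn:expansion}
v(x)=\sum_j\alpha_j(x)v_j\ ,\qquad v_j\in L^2_0(G)\ ,\quad\Vert v_j\Vert\leq1\ ,\quad\sum_j\Vert\alpha_j\Vert_{C^k}\ll1\ ,
\end{equation}
with $\alpha_j$ and $v_j$ real. It follows that $\Vert\Psi_r\Vert_\infty\ll1$ and $\Vert\Psi_r\Vert_{C^k}\ll e^{kr}$ for $r\geq0$. Also, $(\Delta+2)\langle u\rangle=2\langle|\mu|^2\rangle$, so $\langle u\rangle$ has mean one and bounded $C^k$ norm.

\medskip
\noindent{\bf Step 2}.
We compute the mean of $\Psi_r$. Place the base point of $x$ at the origin of the disk, write $q=q(z)dz^2$, and let $x$ have direction $e^{i\alpha}$. Then
$$
\varphi(xa_r)=\tfrac14\,e^{2i\alpha}\,q\bigl(e^{i\alpha}\tanh(r/2)\bigr)\sech^4(r/2)\ .
$$
The average over $\alpha$ of $\varphi(x)\varphi(xa_r)$ is zero, and that of $\overline{\varphi(x)}\varphi(xa_r)$ is $|\mu|^2\sech^4(r/2)$. Hence $\int_\Omega\Psi_r=\frac12\sech^4(r/2)$, for both choices of $f$. The main terms of $P_t$ and $Q_t$ will come from the two identities
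\begin{equation}\label{eqn:four-thirds}
\int_0^\infty\sech^4(r/2)\,dr=\frac43\ ,\qquad 1+\frac12\int_0^\infty e^{-r}\sech^4(r/2)\,dr=\frac43\ .
\end{equation}

\medskip
\noindent{\bf Step 3}.
Let $\kappa=\vartheta/k$ and $r_0=\kappa\log p$, so that $r_0<\ell_t/2$. Since $T/p\gg p$, Proposition \ref{prop:duke} gives for $t\in\Tcal(T)$ and $0\leq r\leq r_0$
$$
C_i(t,r)=\tfrac12\sech^4(r/2)|\Sigma_t|+O(Tp^{-1-\vartheta})\ ,\qquad\int_{\Sigma_t}\langle u\rangle=|\Sigma_t|+O(Tp^{-1-\vartheta})\ .
$$
The kernel in the definition of $Q_t$ equals $e^{-r}+O(e^{-\ell_t/2})$, and $C_2(t,r)\ll|\Sigma_t|$ for all $r$. So the range $r>r_0$ contributes $O(p^{-\kappa}|\Sigma_t|)$ to $Q_t$. By \eqref{eqn:four-thirds},
$$
Q_t=\tfrac43|\Sigma_t|+O(\mathcal E_t)\ ,\qquad P_t=\tfrac43|\Sigma_t|+2\int_{r_0}^{\ell_t/2}C_1(t,r)\,dr+O(\mathcal E_t)\ ,
$$
where $\mathcal E_t=Tp^{-1-\vartheta}\log p+p^{-\kappa}|\Sigma_t|$. By \eqref{eqn:traces} and \eqref{eqn:total}, $\sum_t\mathcal E_t\ll T^2p^{-3-c}$.

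The remaining integral is over an interval of length $O(\log p)$. It therefore suffices to show that, for every $r\geq r_0$ and every choice of signs $b_t=\pm1$,
\begin{equation}\label{eqn:long}
\sum_{t\in\Tcal(T),\ \ell_t\geq2r}b_t\,C_1(t,r)\ll T^2p^{-3-c}\ .
\end{equation}

\medskip
\noindent{\bf Step 4}.
Identify each $\Sigma_t$ in \eqref{eqn:long} with its lift to $\Dcal$. For $x\in\Sigma_t$ write $xa_r=\delta x'$, with $\delta\in\Ocal^1$ and $x'\in\Dcal$. Let $\lambda$ be the measure on $G$ obtained by pushing forward arc length on these $\Sigma_t$ under $x\mapsto\delta\bmod\pfrak$. By \eqref{eqn:total}, $\lambda(G)\ll T^2p^{-3+\eps}$.

Let $\gamma\in\Gamma$ be the element of trace $t$ with $\gamma x=\pm xa_{\ell_t}$, and put $\delta'=\delta^{-1}\gamma$. Then $\delta'x=\pm x'a_{\ell_t-r}$. Since $\Dcal$ is bounded and $e^r\leq e^{\ell_t/2}\leq2T$, the matrix norms of $\delta$ and $\delta'$ satisfy
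$$
|\delta|\leq X:=Ce^{r/2}\ ,\qquad|\delta'|\leq X':=2CTe^{-r/2}\ ,
$$
for an absolute constant $C\geq1$. Here $p^{\kappa/2}\leq X\leq X'$ and $XX'\asymp T$. The pair $(\delta,\delta')$ determines $\gamma$, so it arises from a set of points $x$ of length $O(1)$. Theorem \ref{thm:count} below therefore gives $c_1>0$ such that
$$
\lambda(hH)\ll T^2p^{-3-c_1}
$$
for every coset of a proper subgroup.

By \eqref{eqn:expansion}, the sum in \eqref{eqn:long} equals $\sum_{j,j'}(v_j,\rho(w_{jj'})v_{j'})$, where $w_{jj'}$ is the push-forward of $b_t\,\alpha_j(x)\alpha_{j'}(x')\,dx$. We have $|w_{jj'}|\leq\Vert\alpha_j\Vert_\infty\Vert\alpha_{j'}\Vert_\infty\lambda$. After normalizing, Lemma \ref{lem:flat} with $\beta=c_1/4$ gives
$$
\Vert\rho(w_{jj'})\Vert_{L^2_0}\ll\Vert\alpha_j\Vert_\infty\Vert\alpha_{j'}\Vert_\infty\,T^2p^{-3+\eps-c}\ ,
$$
where $c$ does not depend on $\eps$. Take $\eps=c/2$ and sum over $j,j'$. This proves \eqref{eqn:long}, and with it Proposition \ref{prop:key}. \qed

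\section{Further results}

\subsection{Metrics of variable curvature}

\begin{proof}[Proof of Corollary \ref{cor:metrics}]
A smooth metric that is $C^0$-close to that of $M(\pfrak)$ defines a nearby point $M'$ of Teichm\"uller space. If its area is $4\pi(g-1)$, then by \cite{OPS} its height is at least $\Hscr(M')$, with equality only if it is hyperbolic. By Theorem \ref{thm:main}, $\Hscr(M')>\Hscr(M(\pfrak))$ unless $M'=M(\pfrak)$. The second assertion holds because the three primes above $p$ give distinct points of $\mathcal M_g$.
\end{proof}

\subsection{The systole}

\begin{proof}[Proof of Theorem \ref{thm:systole}]
By Proposition \ref{prop:duke}, every $t\in\Tcal$ is a trace. Let $t_0\in\Tcal$ have least absolute value. It is unique, since $-t_0\not\equiv2\bmod\pfrak^2$. So $\mathcal S$ consists of the closed geodesics of trace $t_0$, and these are primitive. By \eqref{eqn:generator}, $2-\varpi^2\in\Tcal$, and hence $|t_0|\asymp p^2$. Write $t_0=2-n\varpi^2$. All conjugates of $n$ are bounded, so $n$ lies in a finite set independent of $\pfrak$.

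Call $\pfrak$ exceptional if $\sigma_it_0+2<1/\log p$ for $i=2$ or $i=3$. In that case $|\sigma_i\varpi|$ is within $O(1/\log p)$ of one of the finitely many numbers $2|\sigma_in|^{-1/2}$. Consider the class of $(\log|\sigma_2\varpi|,\log|\sigma_3\varpi|)$ in the quotient of $\R^2$ by the lattice coming from the units. A nontrivial character of this torus defines a unitary Hecke character that is not a power of the norm. By Hecke's prime number theorem for such characters \cite{Hecke}, the classes are equidistributed as $\pfrak$ varies. The exceptional primes therefore have density zero.

If $\pfrak$ is not exceptional, then $D_{t_0}=\Nm(n)\Nm(t_0+2)\gg p^2/(\log p)^2$, and so $|\Sigma_{t_0}|\gg p^{1-\eps}$. Proposition \ref{prop:key} with $T=|t_0|$ gives
$$
P_{t_0}=\tfrac43|\Sigma_{t_0}|\bigl(1+O(p^{-c})\bigr)\ .
$$
By Lemma \ref{lem:variation} and \eqref{eqn:mass}, this is \eqref{eqn:design}.

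In particular, if $p$ is large and $\mu\neq0$, then some $d\ell_\gamma(\mu)$ with $\gamma\in\mathcal S$ is nonzero. The function $\sum_{\gamma\in\mathcal S}\ell_\gamma$ is $G$-invariant, so these derivatives add up to zero. Hence $\min_{\gamma\in\mathcal S}d\ell_\gamma(\mu)$ is negative on the unit sphere, and by compactness it is bounded away from zero there. As $\sys\leq\min_{\gamma\in\mathcal S}\ell_\gamma$, with equality at $M(\pfrak)$, this surface is a strict local maximum.
\end{proof}

\section{Counting quaternions}

\subsection{Factorizations in a congruence subgroup}
This section uses only Section \ref{sec:prelim}. Fix Euclidean norms $|\cdot|_i$ on the three real completions of $B$, and write $|\cdot|=|\cdot|_1$. Elements of $\Ocal^1$ are bounded at $\sigma_2$ and $\sigma_3$.

The expected number of pairs $\delta,\delta'\in\Ocal^1$ with $|\delta|\leq X$, $|\delta'|\leq X'$ and $\delta\delta'\in\Gamma\setminus\{1\}$ is of order $(XX')^2p^{-3}$. We show that confining $\delta$ to a coset saves a power of $p$. It is essential that this remains true down to $XX'\asymp p^2$, where the first such pairs appear.

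\begin{theorem}\label{thm:count}
Given $\kappa>0$ and $A$, there is $c>0$ such that the following holds. Let $p^\kappa\leq X\leq X'\leq p^A$, and let $hH$ be a coset of a proper subgroup of $G$. Then the number of pairs $\delta,\delta'\in\Ocal^1$ with
$$
|\delta|\leq X\ ,\quad|\delta'|\leq X'\ ,\quad\delta\delta'\in\Gamma\setminus\{1\}\ ,\quad\delta\bmod\pfrak\in hH
$$
is $O\bigl((XX')^2p^{-3-c}\bigr)$.
\end{theorem}

We need three lemmas. The first is the usual lattice point bound from the spectral gap.

\begin{lemma}\label{lem:ball}
For $X\geq2$, the number $\Ncal(X)$ of $\delta\in\Ocal^1$ with $|\delta|\leq X$ and $\delta\bmod\pfrak\in hH$ satisfies $\Ncal(X)\ll X^2/p+X^{5/4}$.
\end{lemma}

\begin{proof}
We may assume $-1\in H$. Let $\Gamma_H\subset\Ocal^1$ be the preimage of $H$. The orbifold $\Gamma_H\backslash\mathbb H$ has area $\gg p$. It is covered by $M$, so it satisfies \eqref{eqn:gap}. We are counting $\gamma\in\Gamma_H$ with $d(z,\gamma z')\leq R$, for two points $z,z'$ and $e^R\asymp X^2$.

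Let $e_z$ be the sum over $\Gamma_H$ of the translates of the indicator function of the unit ball at $z$. Since $\Gamma_H\subset\Ocal^1$, its $L^1$ and $L^2$ norms on the quotient are $O(1)$. Let $K$ be convolution with the indicator function of a ball of radius $R+2$. Then $\Ncal(X)\ll(Ke_z,e_{z'})$. The constants contribute $O(e^R/p)$. On their orthogonal complement, $K$ has norm $O((1+R)e^{(1/2+\theta)R})$, and $1+2\theta<5/4$.
\end{proof}

The other two lemmas count points on a quadric by cutting it into conics. This is a classical device, used for spherical caps in \cite{BR}, for example. Call $S\subset\Ocal$ \emph{admissible} if its elements have the same reduced norm and have size at most $p^{O(1)}$ at all three real places.

\begin{lemma}\label{lem:conic}
An admissible set contained in an affine $F$-plane has $O(p^\eps)$ elements.
\end{lemma}

\begin{proof}
We may assume that $S$ contains three points $x_0,x_1,x_2$. They are not collinear, because $N$ is anisotropic. Put $v=x_1-x_0$ and $\omega=(x_2-x_0)\bar v$. Then $K=F(\omega)$ is a quadratic subfield of $B$, and for $x\in S$ the element $y=(x-x_0)\bar v$ is an integer of $K$.

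Let $w$ be the projection of $x_0\bar v$ to $K$, orthogonal for the norm form. The equation $N(x)=N(x_0)$ becomes $N(y+w)=N(w)$. With $e=\tr(\omega)^2-4N(\omega)\neq0$, Cramer's rule gives $ew\in\ofrak[\omega]$. Thus $x$ is determined by $z=e(y+w)$, an integer of $K$ with prescribed relative norm and with conjugates of size $p^{O(1)}$.

If the norm is zero, then $z=0$. Otherwise the divisor bound leaves $O(p^\eps)$ possibilities for the ideal $(z)$. Each has $(\log p)^{O(1)}$ generators of this size, since a field of degree six contains $O(1)$ units whose logarithmic embedding lies in a given unit cube.
\end{proof}

We shall often use the following fact. Nonzero elements of $\ofrak$ that are bounded at $\sigma_2,\sigma_3$ are $\gg1$ in absolute value. Consequently $O(R)$ of them have absolute value at most $R$.

For $\alpha\in B$ set $\hgt(\alpha)=\prod_i|\alpha|_i$. Then $\hgt(\alpha)\gg\Nm(N(\alpha))^{1/2}\geq1$ for nonzero $\alpha\in\Ocal$. An element $\alpha$ of an $\ofrak$-lattice $\Lambda\subset B$ is \emph{primitive} if $\alpha\neq0$ and $\Lambda\cap F\alpha=\ofrak\alpha$. Every $F$-line through the origin contains a primitive element, as $\ofrak$ is a principal ideal domain.

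\begin{lemma}\label{lem:slice}
Let $\Lambda\subset B$ be an $\ofrak$-lattice of covolume $V$ in $B\otimes_\Q\R$, and let $\alpha\in\Lambda$ be primitive. Let $S$ be admissible, and suppose that every difference $y$ of two elements of $S$ satisfies
$$
\tr(\Lambda y)\subset\ofrak\ ,\qquad\tr(\alpha y)=0\ ,\qquad|y|\ll R\ ,\qquad|y|_2,|y|_3\ll1\ .
$$
Then $\#S\ll p^\eps\bigl(1+R\,(V/\hgt(\alpha))^{1/3}\bigr)$.
\end{lemma}

\begin{proof}
Project $\Lambda$ orthogonally to $\alpha$ at each real place. The image is a lattice in a product of three $3$-dimensional spaces, of covolume comparable to $V'=V/\hgt(\alpha)$. By Minkowski's theorem, there is $\beta\in\Lambda\setminus F\alpha$ whose projection has size $O(V'^{1/3})$ at $\sigma_1$ and at most $1$ at $\sigma_2,\sigma_3$.

For a difference $y$, the integer $\tr(\beta y)$ can be computed from this projection. So it is $O(RV'^{1/3})$, and it is bounded at $\sigma_2,\sigma_3$. Hence $\tr(\beta x)$ takes $O(1+RV'^{1/3})$ values on $S$. Each value, together with the value of $\tr(\alpha x)$, confines $x$ to an affine plane. Now apply Lemma \ref{lem:conic}.
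\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}
Since $\delta^{-1}=\bar\delta$, the condition $\delta\delta'\in\Gamma\setminus\{1\}$ means that $\delta'=\bar\delta+\varpi\xi$ with $0\neq\xi\in\Ocal$. Put $Y=X'/p$. By \eqref{eqn:generator}, $|\xi|\ll Y$, and $\xi$ is bounded at $\sigma_2,\sigma_3$. The equation $N(\delta')=1$ becomes
\begin{equation}\label{eqn:basic}
\tr(\delta\xi)=-\varpi n\ ,\qquad n:=N(\xi)\neq0\ .
\end{equation}
In particular, $1\ll|n|\ll|\delta|Y/p$. We must save a power of $p$ over
$$
E:=(XX')^2p^{-3}=X^2Y^2/p\ .
$$

\medskip
\noindent{\bf Case 1}. Suppose $Y\geq p^{3/10}$ and $X\leq p$.
Fix $\delta$, and then one of the $O(|\delta|Y/p)$ values of $n$. By \eqref{eqn:basic}, Lemma \ref{lem:slice} applies to the set of possible $\xi$, with $\Lambda=\Ocal$, $\alpha=\delta$ and $R=Y$. Here $\delta$ is primitive because it is a unit, and $\hgt(\delta)\asymp|\delta|$. So the number of pairs with a given $\delta$ is
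$$
\ll p^\eps\,\frac{|\delta|Y}{p}\bigl(1+Y|\delta|^{-1/3}\bigr)\leq p^\eps\,\frac{XY}{p}\bigl(1+YX^{-1/3}\bigr)\ .
$$
By Lemma \ref{lem:ball}, the total is
$$
\ll p^\eps E\Bigl(\frac{\Ncal(X)}{XY}+\frac{\Ncal(X)}{X^{4/3}}\Bigr)
\ll p^\eps E\Bigl(\frac{X}{pY}+\frac{X^{1/4}}{Y}+\frac{X^{2/3}}{p}+X^{-1/12}\Bigr)\ .
$$
The last bracket is $O(p^{-1/20}+p^{-\kappa/12})$.

\medskip
\noindent{\bf Case 2}. Suppose $Y\geq p^{3/10}$ and $X>p$.
Fix $\delta$, and let $S$ be the set of possible $\delta'$. The lattice $\Lambda=\varpi^{-1}\Ocal+\ofrak\,\varpi^{-2}\delta$ has covolume $\asymp p^{-5}$. By \eqref{eqn:basic}, it pairs integrally with all differences of elements of $S$.

Minkowski's theorem gives a nonzero element of $\Lambda$ with $\hgt\ll p^{-5/4}$. Passing to a primitive element on the same line does not increase $\hgt$. After multiplying by a unit, we obtain a primitive $\alpha$ with $|\alpha|_2,|\alpha|_3\asymp1$. As $\varpi^2\alpha\in\Ocal$, the number $b=\hgt(\alpha)\asymp|\alpha|$ satisfies $p^{-2}\ll b\ll p^{-5/4}$.

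The function $\tr(\alpha\delta')$ takes $O(1+X'b)$ values on $S$. Applying Lemma \ref{lem:slice} to each level set, we get
$$
\#S\ll p^\eps(1+X'b)\bigl(1+X'(p^5b)^{-1/3}\bigr)\ll p^\eps\bigl(Y+Y^2p^{-1/2}\bigr)\ .
$$
In this case Lemma \ref{lem:ball} gives $\Ncal(X)\ll X^2p^{-3/4}$. So the total is
$$
\ll p^\eps E\,p^{-3/4}\bigl(p/Y+p^{1/2}\bigr)\ll E\,p^{-1/20+\eps}\ .
$$

\medskip
\noindent{\bf Case 3}. Suppose $Y<p^{3/10}$.
If there is any pair at all, then $X\gg p/Y\geq p^{7/10}$. This time we fix $\xi$ first. There are $O(XY/p)$ values of $n$. For each of them there are $O(p^\eps Y^2)$ elements $\xi$, as one sees by fixing two coordinates in an $\ofrak$-basis of $\Ocal$ and using Lemma \ref{lem:conic}. Since $0<\Nm(n)\ll Y^2<p^{3/5}$, the matrix $\xi\bmod\pfrak$ is invertible.

By Dickson's classification, $H$ is contained in a Borel subgroup, or is contained in the normalizer of a torus, or has order at most $120$. A coset of a Borel subgroup lies in a hyperplane $\tr(ax)=0$ of $M_2(\Fp)$, with $a$ of rank one. In the other two cases, $hH$ is covered by $O(1)$ subspaces of dimension two, each of which has a two dimensional annihilator. So in all cases $hH$ is covered by $O(1)$ hyperplanes $\tr(ax)=0$, with $a$ not a multiple of $\xi\bmod\pfrak$.

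Fix one of them, lift $a$ to $\Ocal$, and let $\Lambda=\Ocal+\ofrak\,\varpi^{-1}a$. This lattice has covolume $\asymp p^{-1}$, and it pairs integrally with the $\delta$ in question. By the choice of $a$, we have $\Lambda\cap F\xi\subset\Ocal$. So a primitive element $\alpha\in\Lambda\cap F\xi$ has $\hgt(\alpha)\gg1$. By \eqref{eqn:basic}, $\tr(\alpha\delta)$ is determined by $\xi$. Lemma \ref{lem:slice} then leaves $O(p^\eps Xp^{-1/3})$ choices for $\delta$, and the total is
$$
\ll p^\eps\cdot\frac{XY}{p}\cdot Y^2\cdot Xp^{-1/3}=p^\eps E\,Yp^{-1/3}\leq E\,p^{-1/30+\eps}\ .
$$

\medskip
The three cases prove the theorem, with any $c<\min(1/30,\kappa/12)$. \qed

\end{document}
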